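\documentclass[11pt,letterpaper]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\newcommand{\E}{\mathbb{E}}
\newcommand{\Eb}{\overline{\mathbb{E}}}
\newcommand{\1}{\mathbf{1}}
\newcommand{\K}{\mathcal{K}}
\newcommand{\Ent}{\operatorname{Ent}}
\newcommand{\KL}{\operatorname{KL}}
\newcommand{\cost}{\operatorname{cost}}
\newtheorem{theorem}{Theorem}[section]
\newtheorem*{maintheo}{Main Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{claim}[theorem]{Claim}
\newtheorem{proposition}[theorem]{Proposition}

\begin{document}
\title{Randomized Lifting with a Gadget of Constant Size}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study the communication version of an arbitrary query problem, in which every input bit is split between Alice and Bob by a gadget. The general theorems that turn randomized query lower bounds into communication lower bounds use gadgets that grow with the number of input bits. Whether one fixed gadget suffices is a central open question.

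We show that a fixed gadget suffices up to a quasi-polynomial loss. There is a finite gadget $g$ such that, for every partial function or search problem $S$, a $d$-bit randomized protocol for $S\circ g^n$ yields a randomized decision tree for $S$ of depth $2^{O(\log^3 d)}$. The bound does not depend on $n$, and there is no restriction on the number of rounds or the form of the messages. The same holds for the index, inner product and disjointness gadgets of large enough constant size.
\end{abstract}

\section{Introduction}

This paper is about transferring lower bounds from queries to communication. Babichenko, Dobzinski and Nisan \cite{BDN} prove the hardness of local search by two such transfers. The first applies the randomized simulation theorem of G\"o\"os, Pitassi and Watson \cite{GPW}. That theorem covers every query problem, but its gadget has polynomial size and inflates the instance. The second uses a gadget of constant size and gives optimal bounds, but it depends on a result for pebbling games \cite{GP}. One would like a theorem that covers every problem and has a constant-size gadget.

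\medskip\noindent
\textbf{Definition:} Let $S\subseteq\{0,1\}^n\times O$ be a search problem and let $g:X\times Y\to\{0,1\}$. In the problem $S\circ g^n$, Alice holds $x\in X^n$, Bob holds $y\in Y^n$, and they must find a solution of $S$ for $z=(g(x_i,y_i))_{i\le n}$. We write $R^{dt}$ and $R^{cc}$ for bounded-error randomized query complexity and public-coin communication complexity. Partial functions are a special case.
\medskip

For a fixed gadget, $R^{cc}(S\circ g^n)=O(R^{dt}(S))$. A lifting theorem is a converse. The general lifting theorems, both deterministic \cite{RM,LMMPZ} and randomized \cite{GPW,CFKMP}, need alphabets of size at least $n$. Reaching constant size is a major open problem \cite{BK,GSTW,PS}, and the disperser property behind the usual deterministic proofs fails for small index gadgets \cite{BK}.

Constant-size gadgets are known to lift particular lower bound methods: approximate degree \cite{She}, critical block sensitivity \cite{HN,GP}, and the classical adversary bound \cite{ABK}. For total Boolean functions these are polynomially related to $R^{dt}$, but in general they are not. All three are constant for Forrelation, which needs $\tilde\Omega(\sqrt n)$ queries \cite{AA,ABK}. Query complexity itself has been lifted with constant-size gadgets against protocols in which one player sends only parities \cite{BK,PS}. Our theorem applies to all problems and all protocols.

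\begin{maintheo}
There is a finite gadget $g$ such that for every $n$ and every search problem $S$ on $n$ bits,
\[
R^{dt}(S)\le 2^{O(\log^3(d+2))},\qquad\text{where } d=R^{cc}(S\circ g^n).
\]
\end{maintheo}

Thus the two complexities are quasi-polynomially related, uniformly in $n$. The theorem passes to every gadget that contains $g$ as a submatrix, which includes index, inner product and disjointness on a large enough constant number of bits. We do not obtain the linear relation that one hopes for, or even a polynomial one. In particular, the theorem does not replace the optimal bounds of \cite{BDN} for specific graphs. We have not tried to make the gadget small.

A protocol can use a small gadget in two ways that large gadgets suppress. It can collect tiny biases from very many coordinates, as a majority vote does. It can also create large biases at locations that the players know but the transcript does not show. Random sampling deals with the first, and revealing the locations deals with the second. The difficulty is that each remedy can recreate the other problem. We therefore remove the tiny biases in advance, in a way that does not require their locations to be public.

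The proof has three steps. The first reduces the number of coordinates to $2^{O(d)}$. The second replaces each tiny bias by a larger bias that is present with small probability. The map that does this is nonlinear, but it almost commutes with conditional expectations, so it creates few new tiny biases. This map is a variant of the quasi-linear map of Kalton and Peck \cite{KP}, and our estimate is a martingale form of the commutator estimates of Rochberg and Weiss \cite{RW}.

The third step simulates the resulting protocol. As in \cite{GPW}, the speaker splits her input distribution into pieces and fixes a few coordinates in each. Our pieces come from a minimization problem. We show that they look uniform to the other player by a hypercontractive argument in the style of \cite{KKL,Fri}.

\section{The Simulation Theorem}

We prove a stronger statement, in which the decision tree samples the whole transcript.

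\begin{theorem}\label{thm:sim}
There are a finite gadget $g$ and distributions $\mu_0,\mu_1$ on $g^{-1}(0),g^{-1}(1)$ with the following property. For every $T$-bit protocol and every $\varepsilon_0\in(0,1/2)$, there is a randomized decision tree of depth $2^{O(\log^3(T/\varepsilon_0))}$ whose output on every $z\in\{0,1\}^n$ is within total variation distance $\varepsilon_0$ of the transcript on $(x,y)\sim\mu_{z_1}\otimes\dots\otimes\mu_{z_n}$.
\end{theorem}

The Main Theorem follows by taking $\varepsilon_0$ to be a small constant. Throughout, $A\lesssim B$ means $A\le CB$ for an absolute constant $C$, and $c$ denotes a small positive constant. Constants may depend on the gadget, which is fixed.

We use two standard facts about product spaces in which every atom of every factor has probability bounded below by a constant \cite{OD,DS}. Let $U_\rho$ be the operator that keeps each coordinate with probability $\rho$ and resamples it otherwise.
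\begin{itemize}
\item \emph{Hypercontractivity.} For every $\rho<1$ there is $q<2$ such that $\|U_\rho f\|_2\le\|f\|_q$, $\|U_\rho f\|_{q/(q-1)}\le\|f\|_2$, and $\langle f,U_\rho h\rangle\le\|f\|_q\|h\|_q$.
\item \emph{Log-Sobolev inequality.} $\Ent(f^2)\lesssim\sum_i\E\operatorname{Var}_if$, where $\Ent(a)=\E[a\log a]-\E a\log\E a$.
\end{itemize}
If $W$ is a tensor product of conditional expectation operators, each of norm at most $\rho$ on mean-zero functions, then $W=W'U_\rho$ for an $L^2$ contraction $W'$. So hypercontractivity applies to $W$ as well.

\section{Proof of Theorem \ref{thm:sim}}

We fix the public coins of the given protocol. At the price of doubling $T$, the players alternate and send one bit each. Steps 1 and 2 keep the protocol tree, but change the players' strategies and add new public coins. These changes never depend on $z$.

\paragraph{Step 1} We pass to a protocol that reads only $(2^T/\varepsilon_0)^{O(1)}$ coordinates.
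\paragraph{Step 2} We pass to a \emph{sparse} protocol, in which biases below a quasi-polynomially small threshold have negligible total weight.
\paragraph{Step 3} We simulate a sparse protocol by a decision tree.

\subsection{Starting Point: The Gadget}

Let $r=32$ and $\rho=10^{-4}$. Let $\Lambda^k$ be the degree-$k$ part of the exterior algebra over $\mathbb F_2$ on $2r$ generators. For $a,b\in\Lambda^r$ put $\langle a,b\rangle=a\wedge b\in\Lambda^{2r}\cong\mathbb F_2$. Define
\[
g_0((a,s),(b,t))=\langle a,b\rangle+s+t\qquad(a,b\in\Lambda^r,\ s,t\in\mathbb F_2).
\]
For $f\in\Lambda^1$, the space $V_f=f\wedge\Lambda^{r-1}$ is orthogonal to itself. Hence the rectangles
\[
\{(a+v,s+\langle v,b\rangle):v\in V_f\}\times\{(b+v,t+\langle a,v\rangle):v\in V_f\}
\]
are monochromatic and partition the matrix of $g_0$. Given a bit $z$, choose $(x,y)\in g_0^{-1}(z)$ and $f$ uniformly, and let $R$ be the rectangle through $(x,y)$.

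The inputs $x$ and $y$ are each uniform. Given $R$, they are independent and uniform on its sides. The joint law of one player's input and that player's side of $R$ does not depend on $z$.

\begin{lemma}\label{lem:gadget}
Draw $R,R'$ independently given $x$. Every mean-zero $\phi$ satisfies $\|\E[\phi(x)\mid R,R']\|_2\le(\rho/2)\|\phi\|_2$. The same holds for $y$.
\end{lemma}
\begin{proof}
Alice's sides are $x+H$ and $x+H'$. The subgroups $H,H'$ are determined by uniform pairs $(f,b),(f',b')$ that are independent of $x$ and of each other. Given $R,R'$, the input is uniform on a coset of $H\cap H'$. So the squared singular values are the probabilities that characters are trivial on $H\cap H'$.

Suppose that the nontrivial character $(a,s)\mapsto\langle a,\alpha\rangle+\sigma s$ is trivial on $H\cap H'$. This group contains $(v,\langle v,b\rangle)$ for every $v\in f\wedge f'\wedge\Lambda^{r-2}$ that is orthogonal to $b+b'$. Therefore $f\wedge f'\wedge\beta=0$ for one of the two elements $\beta=\alpha+\sigma b$ and $\beta=\alpha+\sigma b+b+b'$. Each of these is zero with probability at most $2^{-r}$.

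A nonzero element of degree $k$ is annihilated by a subspace of $\Lambda^1$ of dimension at most $k$, because it is divisible by the product of a basis of that subspace. The probability in question is thus at most $2(2^{-r}+2^{-r}+2^{1-r})\le\rho^2/4$.
\end{proof}

We now take three independent copies of $(x,R,y)$ with the same $z$. From here on these letters denote the triples. Lemma \ref{lem:gadget} and the properties before it remain true. The lemma implies that the incidence graph between one player's inputs and the values of $R$ is connected.

A pair at \emph{level} $\tau\in[0,1]$ is obtained as follows. Each player independently keeps her triple with probability $\tau$, and otherwise erases one random entry. The gadget $g$ takes two triples with one erased entry each, and evaluates $g_0$ at the first position erased in neither. The distribution $\mu_z$ is the law at level $0$.

The players can generate a lower level from a higher one by private erasures. To \emph{raise} a coordinate is to give the players a higher level and let them perform these erasures. This does not change the law of the transcript.

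We work at levels in $[1/4,3/4]\cup\{1\}$, where all atoms have constant probability. Connectivity has two consequences there. First, the two players' symbols have maximal correlation at most $1-c$. Second, below level $1$, any two pairs in the support are joined by a sequence of single erasures and their reverses.

\subsection{Biases and Potentials}

Given the public coins, a protocol reaches node $v$ with probability $A_v(x)B_v(y)$. Alice's \emph{plan} $A$ is nonnegative and equals $1$ at the root. It satisfies $A_v=A_{v0}+A_{v1}$ at her nodes and $A_v=A_{v0}=A_{v1}$ at Bob's nodes. Every such family is the plan of a strategy.

Fix $z$ and a coordinate $i$. As functions of $\xi=(x_i,y_i)$, with everything else fixed, write
\[
A_v=\bar A(1+u(x_i)),\qquad B_v=\bar B(1+u'(y_i)),\qquad L=A_vB_v=M(1+w(\xi)),
\]
where the \emph{biases} $u,u',w$ have mean zero. We write $\|\cdot\|$ for the $L^2$ norm in $\xi$. It is equivalent to the supremum norm, and all biases are $O(1)$.

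There are two laws on the public coins, the other coordinates and the leaf. The \emph{true law} $\E$ gives the leaves weights $M$. The \emph{decoupled law} $\Eb$ gives them weights $\bar A\bar B$, as if $x_i$ and $y_i$ were independent. Note that $M\lesssim\bar A\bar B$.

Under the decoupled law, $u+u'$ is a martingale along the path from the root. Let $\Delta_t$ be its increment in round $t$, and let $s_t$ be the larger of the two possible values of $\|\Delta_t\|$. The speaker knows $s_t$ before she speaks, and it does not depend on $z$. Since $\Delta_t$ has conditional mean zero and takes two values,
\begin{equation}\label{eq:two}
\Eb[s_t\|\Delta_t\|]\le2\Eb\|\Delta_t\|^2 .
\end{equation}
Let $\chi_\Theta(t)=\min(t^2,\Theta t)$. With $w$ taken at the leaf, define
\[
F=\E\|w\|^2,\qquad H=\E\chi_\Theta(\|w\|)\le F.
\]

\begin{lemma}\label{lem:mart}
Let $w_0,\dots,w_m$ be a martingale in a Hilbert space, with increments $dw_j$. Let $\sigma$ be the first $j$ with $\|w_j\|>\Theta$. Then
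\[
\Theta^2\Pr[\sigma<\infty]+\E\sum_{j\le\sigma}\chi_\Theta(\|dw_j\|)+\E\min(\max_j\|w_j\|,\Theta)^2\lesssim\E\chi_\Theta(\|w_m\|).
\]
\end{lemma}
\begin{proof}
The function $\tilde\chi(w)=\Theta\sqrt{\Theta^2+\|w\|^2}-\Theta^2$ is convex and comparable to $\chi_\Theta(\|w\|)$. Its Hessian is at least $cI$ on the ball of radius $2\Theta$. This bounds the first two terms. For the third, split $w_m$ according to whether $\|w_m\|\le\Theta$. Apply Doob's $L^2$ inequality to the small part and his weak $L^1$ inequality to the large part.
\end{proof}

\begin{lemma}\label{lem:laws}
At every fixed depth, $\Eb\chi_\Theta(\|u\|+\|u'\|)\lesssim H$. In particular, $\Eb\sum_t\|\Delta_t\|^2\lesssim F$.
\end{lemma}
\begin{proof}
Stop at that depth, or earlier if $\|u\|+\|u'\|$ exceeds a small constant. Only one bias changes in a round, so one of them is still small at the stopping node. There $M\asymp\bar A\bar B$, and $\|w\|\asymp\|u+u'\|\asymp\|u\|+\|u'\|$ by the bound on maximal correlation. The quantity $M\tilde\chi(w)$ is convex and homogeneous in $L$, so its sum over the stopping nodes is at most its sum over the leaves. After an early stop, $\|u\|+\|u'\|$ can grow only by a constant factor. The last assertion is the case $\Theta=1$.
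\end{proof}

Our potential is a version of mutual information that discounts large changes of likelihood. Fix $\delta\in(0,1/2]$. For $\Theta\in(0,1]\cup\{\infty\}$ let
\[
\Omega_\Theta(t)=\min\bigl(1,(\Theta/t)^\delta\bigr),\qquad f_\Theta(r)=\int_1^r(r-t)\,\Omega_\Theta(|\log t|)\,\frac{dt}t .
\]
Thus $f_\infty(r)=r\log r-r+1$, and both $f_\Theta$ and $f_\infty-f_\Theta$ are convex.

Fix a step size $h$ and a list $Q$ of distinct coordinates. For a nonnegative function $L$ of the leaf, the coins and the inputs, let $L^{(j)}$ be its conditional expectation after the first $j$ listed coordinates are raised by $h$. Define
\[
\Phi^Q_\Theta(L)=\sum_{j}\sum_{\text{leaves}}\int L^{(j)}f_\Theta\bigl(L^{(j-1)}/L^{(j)}\bigr),
\]
where the integral is over the coins and the inputs at all levels. This functional is convex and homogeneous. Hence raising a coordinate outside $Q$ cannot increase it. For a protocol, $\Phi_\Theta^Q\le\Phi_\infty^Q\le T$.

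\begin{lemma}\label{lem:cont}
Suppose that $0\le L,L'\le O(1)$ have total mass at most $1$ and $\|L-L'\|_1\le\alpha$. Then $|\Phi^Q_\Theta(L)-\Phi^Q_\Theta(L')|\lesssim\alpha\,(T+\log(2+1/\alpha))$.
\end{lemma}
\begin{proof}
Passing through $\min(L,L')$, we may assume $L=L'+D$ with $D\ge0$ of mass $\alpha$. Subadditivity and Jensen's inequality give $\Phi_\Theta(L)-\Phi_\Theta(L')\le\Phi_\infty(D)\le\alpha\log(C2^T/\alpha)$. Subadditivity of $\Phi_\infty-\Phi_\Theta$ gives $\Phi_\Theta(L')-\Phi_\Theta(L)\le\Phi_\infty(L')+\Phi_\infty(D)-\Phi_\infty(L)$. The last expression is at most the entropy of the bit that separates $D$ from $L'$, which is at most $\alpha\log(e/\alpha)$.
\end{proof}

\begin{lemma}\label{lem:term}
Let $L^\circ=M(1+w^\circ)\ge0$ be a function of one coordinate. Let $L=M(1+w)$ be the result of raising it by $h$, with both levels in $[1/4,3/4]$. Then
\[
hM\chi_\Theta(\|w\|)\lesssim\int Lf_\Theta(L^\circ/L)\lesssim M\|w^\circ\|^2\,\Omega_\Theta(\|w^\circ\|).
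\]
\end{lemma}
\begin{proof}
Since $L\lesssim M$, the integrand is $\gtrsim M\chi_\Theta(|L^\circ-L|/M)$. Every transition that erases at most one entry has probability $\gtrsim h$. By connectivity, one of these transitions has $|L^\circ-L|\gtrsim M\|w\|$. This gives the lower bound.

If $\|w^\circ\|$ is small, the upper bound follows from $f_\Theta(1+t)\lesssim t^2\Omega_\Theta(|t|)$. Otherwise use $f_\Theta(r)\lesssim\Omega_\Theta(1)(1+r\log^+r)$ and $\int L^\circ\log(L^\circ/L)\le\Ent(L^\circ)\lesssim M$.
\end{proof}

\subsection{Step 1: Reducing the Number of Coordinates}

\begin{proposition}\label{pro:few}
Every protocol can be replaced by a protocol at level $1/2$ that reads at most $(2^T/\varepsilon_0)^{O(1)}$ coordinates for each value of its public coins. For every $z$, the law of the transcript changes by at most $\varepsilon_0$.
\end{proposition}
\begin{proof}
Start at level $1/4$ and process the coordinates in order. Alice's \emph{solo law} is the law of her strategy against uniformly random bits from Bob. Her potential is the solo expectation of $\log A_{\rm leaf}$, which lies in $[-T,0]$. Define the same objects for Bob.

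Raise coordinate $i$ to level $1/2$. Given the coins chosen so far, let $V$ be the sum of the solo expectations of $\|u\|^2$ and $\|u'\|^2$ at the leaf. The proof of Lemma \ref{lem:term}, applied to one player's symbol, shows that the raise lowered the sum of the potentials by at least $cV$.

Put $\eta=c'/T$ for a small constant $c'$. Put $s^2=\Gamma V$ and $p=s^2/\eta^4$, where $\Gamma$ is chosen below. If $p\ge1$, do nothing more. Otherwise toss a public coin. With probability $1-p$, both players replace their biases by $0$, and the coordinate is discarded. With probability $p$, each player replaces her bias by $p^{-1/2}\sum_t\Delta_t\1[s_t\le s]$, summed over her own rounds so far. This has norm at most $T\eta^2$, so it defines a plan.

Let $k(u)=\int(1+u)\log(1+u)$. Alice's potential changes by the solo expectation of $p\,k(u^{\rm new})-k(u)$. The first term contributes at most $\frac12+O(\eta)$ times the expectation of $\sum_t\|\Delta_t\|^2\1[s_t\le s]$. By convexity, $k(u)$ contributes at least $\frac12-O(\eta)$ times the same sum, stopped when $\|u\|$ first exceeds $\eta$. The remaining rounds contribute at most $Ts^2V/\eta^2\le\eta V$. So the change is at most $O(\eta V)$, and the values $V$ of all coordinates sum to $O(T)$ in expectation. The expected number of surviving coordinates is therefore $O(\Gamma T^5)$.

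The probability of a leaf changes by at most the mean of
\[
\bar A\bar B\sum_{t,t'}\|\Delta_t\|\|\Delta_{t'}\|\bigl(\1[s_t>s]+\1[s_{t'}>s]\bigr),
\]
where $t$ ranges over Alice's rounds and $t'$ over Bob's. By symmetry, consider the first indicator. Let $Y=\bar A\|\Delta_t\|\1[s_t>s]$ at depth $t$ and $Y'=\bar B\|\Delta_{t'}\|$ at depth $t'$. The value of $Y$ is the same at two siblings, one of which has $\|\Delta_t\|=s_t$. Hence $\|Y\|_q^q\le2^TVs^{q-2}$ for $q<2$, and $\|Y'\|_2^2\le2^TV$. Hypercontractivity bounds the mean of $YY'$ by $\|Y\|_q\|Y'\|_2\le4^TV\Gamma^{1/2-1/q}$.

Summing over leaves, rounds and coordinates, the error is at most $\varepsilon_0/2$ for some $\Gamma=(2^T/\varepsilon_0)^{O(1)}$. Finally, we give up when the number of surviving coordinates exceeds its expectation by a factor of $2/\varepsilon_0$.
\end{proof}

\subsection{Step 2: From Protocols to Sparse Protocols}

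For a function $a\ge0$, let $d_i(a)$ be its standard deviation divided by its mean when only coordinate $i$ varies. Thus $d_i(A_v)=\|u\|$. Let $v_t$ be the node reached after $t$ rounds.

\begin{proposition}\label{pro:sparse}
Let $N\ge\max(T,\log n)$ be large enough. Every protocol at level $1/2$ can be replaced by one at level $1$ such that, for every $z$, the law of the transcript changes by at most $1/N$ and
\begin{equation}\label{eq:sparse}
\E\sum_i\bigl[\chi_\Theta(d_i(A_{v_t}))+\chi_\Theta(d_i(B_{v_t}))\bigr]\le1/N\qquad\text{for all }t.
\end{equation}
Here $\Theta$ depends only on $N$, and $2^{-O(\log^3N)}\le\Theta\le N^{-12}$.
\end{proposition}

Set
\[
\eta=N^{-12},\qquad K=\lceil4\log_2N\rceil,\qquad h=\frac1{4K+4},\qquad P=\lceil C_0/h\rceil,\qquad\delta=\frac\pi{2P},
\]
where $C_0$ is a large constant. We make $K$ passes over the coordinates. A pass has a threshold $\Theta\le\eta$, which determines
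\[
\theta=\Theta\eta^5,\qquad\theta_+=\Theta\eta^2,\qquad\Theta_{\rm next}=\theta\eta^{2P+1/\delta}.
\]
In a pass, each coordinate in turn is raised by $h$ and then \emph{amplified}.

\subsubsection{Amplifying One Coordinate}

Define the \emph{scale} $\ell(s)$ of a positive number by $s=\theta\eta^{\ell(s)}$. Let $\mathbf e_0,\mathbf e_1,\dots$ be the standard basis of $\ell^2$. Let $\varphi(t)=\mathbf e_0$ for $t\le0$, and on $[kP,(k+1)P]$ let $\varphi$ move along the quarter circle from $\mathbf e_k$ to $\mathbf e_{k+1}$ at speed $\delta$. The ideal amplification is the map
\[
\K(w)=\varphi(\ell(\|w\|))\otimes w .
\]
It preserves norms and is $2$-Lipschitz. The players approximate it one round at a time.

The \emph{index} of round $t$ is $\ell(s_t)$, rounded to the nearest even integer if Alice speaks and to the nearest odd integer if Bob speaks. Ties are rounded down, and rounds with $s_t=0$ are ignored. A round of index $j$ has the multiplier $m(t)=\varphi(j)/\cos\delta$ if $j$ is odd and positive, and $m(t)=\varphi(j)$ otherwise. If a round $t$ of Alice and a round $t'$ of Bob have scales that differ by less than $1$, their indices are consecutive. Therefore
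\begin{equation}\label{eq:gram}
\eta<s_t/s_{t'}<1/\eta\quad\Longrightarrow\quad\langle m(t),m(t')\rangle=1 .
\end{equation}

The players draw a public label $k$. It takes each value $k\ge1$ with probability $p_k=\theta_+^2\eta^{2(k-1)P}$, and the value $0$ with the remaining probability $p_0$. Let $\lambda_0=1$ and $\lambda_k=p_k^{-1/2}$ for $k\ge1$. Alice's \emph{formal plan} is $\bar A(1+u_k)$, where
\[
u_k=\lambda_k\sum_tm_k(t)\Delta_t
\]
is summed over her rounds so far. Bob's is $\bar B(1+u'_k)$, defined in the same way. Formal plans satisfy the linear constraints on plans, because $m(t)$ is known before round $t$.

If $k\ge1$ and $m_k(t)\ne0$, then $s_t\le\theta\eta^{(k-1)P}$. Also $m(t)=\mathbf e_0$ whenever $s_t\ge\theta$. Hence
\begin{equation}\label{eq:small}
\|u_k\|\lesssim\eta^2\quad(k\ge1),\qquad\|u_0-u\|\lesssim\theta_+ .
\end{equation}
A formal plan can still be slightly negative. In the new protocol, each bit is sent with probability proportional to the positive part of the formal plan at the corresponding child.

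\begin{lemma}\label{lem:amp}
Amplifying coordinate $i$ changes the law of the transcript by $O(T\eta F)$. For every list $Q$ that avoids $i$ and every $\Theta'\in(0,1]\cup\{\infty\}$,
\[
\Phi^Q_{\Theta'}(L^{\rm new})\le\Phi^Q_{\Theta'}(L)+O(\delta H+N^3\eta F+\eta/n).
\]
For $\Theta'=\Theta_{\rm next}$, this remains true if $i$ is appended to the list on the left side.
\end{lemma}

The proof uses three claims. The first replaces $L^{\rm new}$ by a nearby function whose average is exactly $M$.

\begin{claim}\label{cl:star}
There is a function $L^*(k,\xi)=M(1+w_k^*(\xi))$, with average $M$ over $(k,\xi)$, such that $\|L^{\rm new}-L^*\|_1\lesssim T\eta F$. Pointwise, $L^*(0,\cdot)=(1+O(\theta_+))L$, and $|w_k^*|\le\eta$ for $k\ge1$.
\end{claim}
\begin{proof}
By induction on depth, Alice's new plan is at most the positive part of her formal plan. At each of her nodes, the total shortfall at the children is at most the shortfall at the parent plus the negative parts at the children. By \eqref{eq:small}, a negative part is $O(\theta_+\bar A)$ and occurs only if $\|u\|\gtrsim1$. So Lemma \ref{lem:laws} shows that $L^{\rm new}$ is within $O(T\theta_+F)$ of the formal product $\bar A\bar B(1+u_k)(1+u'_k)$.

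Let $Z=\sum_t\|\Delta_t\|$, so that $\Eb Z^2\lesssim TF$. By \eqref{eq:gram}, the average of the formal product differs from $M$ by
\[
O(\bar A\bar B)\cdot\Bigl(\theta_+^2Z^2+T\eta\sum_ts_t\|\Delta_t\|\Bigr).
\]
By \eqref{eq:two}, these differences total $O(T\eta F)$.

Call an outcome \emph{calm} if $\|u\|+\|u'\|\le\eta$ at the leaf. On calm outcomes, let $L^*$ be the formal product rescaled to have average $M$. On other outcomes, let $L^*(0,\cdot)=L$ and $L^*(k,\cdot)=M$ for $k\ge1$. Those outcomes have decoupled probability $O(F/\eta^2)$, so this costs $O(\theta_+F/\eta^2)=O(\eta F)$. The pointwise bounds follow from \eqref{eq:small}.
\end{proof}

We identify $w^*$ with the vector $(\sqrt{p_k}\,w_k^*)_k$. Put $\mathcal E=\delta^2H+T\eta F$.

\begin{claim}\label{cl:ideal}
$\E\|w^*-\K(w)\|^2\lesssim\mathcal E$.
\end{claim}
\begin{proof}
On outcomes that are not calm, the difference is $O(\theta_+)$, which contributes $O(\eta F)$. On calm outcomes,
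\[
w^*=\sum_tm(t)\otimes\Delta_t+O(\eta Z),\qquad w=\sum_t\Delta_t+O(\eta Z).
\]
We may compute under the decoupled law.

Call round $t$ \emph{good} if $\|\Delta_t\|\ge\eta s_t$. By \eqref{eq:two} and Cauchy--Schwarz, the sum of $\|\Delta_t\|$ over the other rounds has second moment $O(T\eta F)$. We may therefore delete those rounds from both sums. Let $D_j$ be the sum of the good increments of index $j$, and let $D=\sum_jD_j$. Put
\[
d=\min\bigl(\theta,\max_{t\text{ good}}\|\Delta_t\|\bigr),\qquad Y=d+\Bigl(\sum_{j\ge-2}\|D_j\|^2\Bigr)^{1/2}.
\]

We compare each multiplier with $\varphi(\ell(d))$. At index $j$ they differ by $O(\delta)(1+|j-\ell(d)|)$. If $d<\theta$, every good round has index at least $\ell(d)-2$. If $d=\theta$, the indices $j\le0$ contribute no error. For $j\ge\ell(d)+3$ we have $\|D_j\|\le d\eta^{j-\ell(d)-2}$. Only $O(1)$ indices remain, so the first sum equals $\varphi(\ell(d))\otimes D+O(\delta Y)$.

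Next, $\varphi(\ell(d))\otimes D=\K(D)+O(\delta Y)$. Indeed, if $\|D\|\le d$, the error is at most $\delta\|D\|\log(d/\|D\|)\le\delta d$. If $\|D\|>d=\theta$, there is no error. In the remaining case $d<\|D\|\le Td$, so the error is at most $\delta\|D\|\lesssim\delta Y$.

Rounds of index at least $-2$ have $s_t\le\theta_+$, and the index of a round is known before it is played. Orthogonality of martingale increments gives
\[
\Eb Y^2\lesssim\Eb\sum_t\min(\|\Delta_t\|,\theta_+)^2+T\eta F.
\]
By Lemmas \ref{lem:mart} and \ref{lem:laws}, the rounds up to the first time that $\|u+u'\|>\Theta$ contribute $O(H)$. The later rounds contribute $O(T\theta_+^2H/\Theta^2)=O(H)$.
\end{proof}

Now let $Q$ have length $m$. Let $\mathcal F_j$ consist of the leaf, the earlier coins, and all coordinates other than $i$, with the first $m-j$ listed coordinates raised. We include the symbols at all higher levels, so that $\mathcal F_0\subseteq\dots\subseteq\mathcal F_m$. Let $w_j=\E[w\mid\mathcal F_j]$ and $w^*_j=\E[w^*\mid\mathcal F_j]$. From now on, a single subscript refers to this filtration, and $w^*_{j,k}$ is the function with label $k$. The functions that appear in $\Phi^Q(L)$ and $\Phi^Q(L^*)$ are $M_j(1+w_j)$ and $M_j(1+w^*_j)$, with the same $M_j$.

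\begin{claim}\label{cl:comm}
$\E\|w_0^*-\K(w_0)\|^2+\E\sum_{j\ge1}\bigl(\|dw_j^*\|-\|dw_j\|\bigr)^2\lesssim\mathcal E$.
\end{claim}
\begin{proof}
Let $\sigma$ be as in Lemma \ref{lem:mart}, and let $dw_0=w_0$. Define
\[
q_j^2=\sum_{1\le l\le\min(j,\sigma)}\E[\chi_\Theta(\|dw_l\|)\mid\mathcal F_{l-1}],\qquad
S_j=\min\bigl(\theta,\max(q_j,\|w_0\|,\dots,\|w_j\|)\bigr),
\]
and $\varphi_j=\varphi(\ell(S_j))$. Lemma \ref{lem:mart} gives $\E[q_m^2+S_m^2]\lesssim H$.

Sum by parts. A term $(\varphi_j-\varphi_{j-1})\otimes w_{j-1}$ vanishes unless $S_{j-1}<\theta$, and then its norm is at most $\delta S_{j-1}\log(S_j/S_{j-1})\le\delta(S_j-S_{j-1})$. Similarly $\|\varphi_m\otimes w-\K(w)\|\le\delta S_m$. So on every outcome,
\[
\Bigl\|\sum_j\varphi_j\otimes dw_j-\K(w)\Bigr\|\le2\delta S_m .
\]

Let $c_0=0$ and $c_j=\E[\varphi_j\otimes dw_j\mid\mathcal F_{j-1}]$. If $\|w_j\|$ is omitted from the definition of $S_j$, then $\varphi_j$ becomes $\mathcal F_{j-1}$-measurable. It moves by at most $\delta\min(\|dw_j\|,\theta)/q_j$, and it does not move at all if $j>\sigma$. Hence $\|c_j\|\le\delta(q_j^2-q_{j-1}^2)/q_j$, and $\sum_j\|c_j\|\le2\delta q_m$.

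Together with Claim \ref{cl:ideal}, this shows that the martingale $w_j^*-\sum_{l\le j}(\varphi_l\otimes dw_l-c_l)$ has final second moment $O(\mathcal E)$. Its initial value is $w_0^*-\K(w_0)$, and its increments are orthogonal. The claim follows because each $\varphi_j$ is a unit vector.
\end{proof}

\begin{proof}[Proof of Lemma \ref{lem:amp}]
Claim \ref{cl:star} gives the bound on the transcript. By Lemma \ref{lem:cont} and $\log(n/\eta)\lesssim N$, replacing $L^{\rm new}$ by $L^*$ changes a potential by $O(N^2\eta F+\eta/n)$. So we compare $L^*$ with $L$.

Expand $f_{\Theta'}$ around $r=M_j/M_{j-1}$. The linear term averages to zero over $\xi$, so $\Phi^Q_{\Theta'}(L)=\Phi^Q_{\Theta'}(M)+\E\sum_j\mathrm{Gap}_j$, where
\[
\mathrm{Gap}_j=\int(1+w_{j-1})\,G\Bigl(\frac{1+w_j}{1+w_{j-1}}\Bigr)d\xi,\qquad
G(y)=\int_1^y(y-t)\,\Omega_{\Theta'}(|\log rt|)\,\frac{dt}t .
\]
The same formula holds for $L^*$, with $\mathrm{Gap}_j^*$ integrated over $(k,\xi)$. We have $0\le G\le f_\infty$. If $G$ is replaced by $f_\infty$, the expected gaps telescope to at most $F$.

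\emph{The terms with $j<\sigma$.} Here all four biases are $O(\eta)$ pointwise. Let
\[
\Gamma(s)=s\,\Omega_{\Theta'}\bigl(\max(|\log r|,\sqrt s)\bigr).
\]
This function is increasing, concave and $1$-Lipschitz. Since $|\Omega_{\Theta'}(t)-\Omega_{\Theta'}(t')|\le\delta|\log(t/t')|$, we have $G(1+y)=\frac12\Gamma(y^2)+O(\delta y^2)$ for $y=O(\eta)$. Jensen's inequality gives the first bound below, and the pointwise bound $|dw_j|\lesssim\|dw_j\|$ gives the second:
\[
\mathrm{Gap}^*_j\le\tfrac12\Gamma(\|dw^*_j\|^2)+O(\delta)\|dw^*_j\|^2,\qquad
\mathrm{Gap}_j\ge\tfrac12\Gamma(\|dw_j\|^2)-O(\delta)\|dw_j\|^2 .
\]
Lemma \ref{lem:mart} gives $\E\sum_{j<\sigma}\|dw_j\|^2\lesssim H$. By Claim \ref{cl:comm} and Cauchy--Schwarz, these terms increase in total by $O(\delta H+\sqrt{H\mathcal E}+\mathcal E)=O(\delta H+T\eta F/\delta)$.

\emph{The terms with $j\ge\sigma$.} We use $\Pr[\sigma<\infty]\le F/\Theta^2$. The labels $k\ge1$ have total probability $O(\theta_+^2)$, and each $w^*_{j,k}$ is a martingale bounded by $\eta$. These labels contribute $O(\theta_+^2F/\Theta^2)$.

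For the label $0$, write $1+w^*_{j,0}=(1+w_j)(1+e_j)$. When $\xi$ is included in the true law and in the filtration, $e_j$ is a martingale bounded by $O(\theta_+)$. So $\E\sum_{j\ge\sigma}(e_j-e_{j-1})^2\lesssim\theta_+^2F/\Theta^2$. For $|e|\le\eta$,
\[
G(y(1+e))\le G(y)+y\bigl(|e\log y|+e^2\bigr)\le G(y)+2ye^2/\eta+O(\eta)f_\infty(y).
\]
Apply this with $1+e=(1+e_j)/(1+e_{j-1})$. The total increase is $O(\eta F+\theta_+^2F/(\eta\Theta^2))=O(\eta F)$.

\emph{The appended term.} Let $\Theta'=\Theta_{\rm next}$ and $\Psi(t)=t^2\Omega_{\Theta'}(t)$. By Lemma \ref{lem:term}, the new term is $O(\E\sum_kp_k\Psi(\|w^*_{0,k}\|))$. Since $\Psi(t+t')\le2\Psi(t)+2t'^2$, Claim \ref{cl:comm} lets us replace $w_0^*$ by $\K(w_0)$ at cost $O(\mathcal E)$. At most two components $k$ of $\K(w_0)$ are nonzero, and each of them satisfies $\|w_0\|/\sqrt{p_k}\ge\theta\eta^{2P}$. Each contributes at most $\|w_0\|^2(\Theta'/\theta\eta^{2P})^\delta=\eta\|w_0\|^2$.
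\end{proof}

\subsubsection{Iterating the Passes}

\begin{proof}[Proof of Proposition \ref{pro:sparse}]
Consider one pass. Let $\Phi$ be the value of $\Phi_\Theta^{(1,\dots,n)}$ at its start. Let $F_i,H_i$ be the values of $F,H$ when coordinate $i$ is amplified.

First follow the potential of the unprocessed list $(i,\dots,n)$. Raising $i$ deletes its first term. By Lemma \ref{lem:term}, that term is at least $chH_i$ at threshold $\Theta$ and at least $chF_i$ at threshold $\infty$. Lemma \ref{lem:amp} bounds the effect of amplification on the other terms. Since $\delta\lesssim h/C_0$ and potentials are nonnegative,
\[
\sum_iF_i\lesssim T/h,\qquad\sum_iH_i\lesssim(\Phi+N^{-7})/h .
\]

Next follow the potential of the processed list $(1,\dots,i)$ at threshold $\Theta_{\rm next}$. It starts at $0$, and raising the next coordinate does not increase it. By the last part of Lemma \ref{lem:amp}, its final value is at most
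\[
O\Bigl(\delta\sum_iH_i+N^{-7}\Bigr)\le\Phi/2+N^{-6},
\]
provided that $C_0$ is large. This is the value of $\Phi$ for the next pass.

We start with $\Theta=\eta$ and $\Phi\le T$. After $K$ passes, $\Phi\lesssim N^{-3}$ and $\log(1/\Theta)=O(KP\log N)=O(\log^3N)$. The law of the transcript has changed by $O(KT^2\eta/h)\le1/N$.

Finally, raise all coordinates to level $1$. By convexity of $M\tilde\chi(w)$, the resulting $H_i$ is at most a constant times its value when only $1,\dots,i$ are raised by $h$. Lemma \ref{lem:term} now gives $\sum_iH_i\lesssim\Phi/h$. Then \eqref{eq:sparse} follows from Lemma \ref{lem:laws} and $M\lesssim\bar A\bar B$.
\end{proof}

\subsection{Step 3: From Sparse Protocols to Decision Trees}

\begin{proposition}\label{pro:tree}
Let $N\ge(T/\varepsilon_0)^C$ for a large constant $C$. If a protocol at level $1$ satisfies \eqref{eq:sparse} for every $z$, with $\Theta\le N^{-12}$, then a decision tree of depth $\Theta^{-O(1)}$ samples its transcript within distance $\varepsilon_0$.
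\end{proposition}

The remaining notation of Step 2 is no longer needed. Set
\[
\varepsilon=c\varepsilon_0/T,\qquad\kappa=\varepsilon^{C_1},\qquad\nu=\varepsilon\kappa,\qquad W=\varepsilon^{-4},\qquad\lambda=\Theta^{C_2},
\]
for large constants $C_1,C_2$. We take $N\ge1/(\varepsilon^2\kappa)$, so that $\Theta$ is much smaller than $\nu$. Let $U=U_\rho$.

\subsubsection{Irreducible Densities Are Flat}

A \emph{line} is the set obtained by varying one coordinate of a player's input. For $a\ge0$, let $\sigma_i(a)$ be the minimum of a small constant $c_0$ and the standard deviation of $\log a$ on the line in direction $i$. It equals $c_0$ if $a$ has a zero on the line.

We choose $c_0$ so that the following holds whenever $\sigma_i(a)<c_0$ or $d_i(a)<c_0$: the function $a$ varies by a factor of at most $1.1$ on the line, and $\sigma_i(a)$ and $d_i(a)$ are within a factor of $2$. We always have $\sigma_i(aa')\le\sigma_i(a)+\sigma_i(a')$, $\sigma_i\le2d_i$ and $d_i\lesssim\sigma_i$.

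Let $\psi(t)=t^2/\sqrt{1+t/\Theta^2}$. This function is convex and comparable to $\min(t^2,\Theta t^{3/2})$, so $\psi\lesssim\chi_\Theta$ on bounded intervals. Since $\psi(t)/t^2$ is decreasing, $\sqrt\psi$ is subadditive and $t\psi'(t)\le2\psi(t)$. Define the homogeneous functional
\[
\cost(a)=\E\Bigl[a\sum_i\psi(\sigma_i(a))\Bigr]+\nu\Ent(a),
\]
where the expectation is uniform.

Let $a$ be a density on a set $I$ of coordinates, and let $a_J$ be its marginal on $J\subseteq I$. We may split $a$ into nonnegative summands. A summand may be discarded, at price $\kappa$ per unit of mass. It may also be split according to the value of $x_J$, at price $\lambda|J|$ per unit of mass. The resulting parts are then functions on $I\setminus J$. Call $a$ \emph{irreducible} if no such operation makes the total cost plus price smaller than $\cost(a)$.

\begin{lemma}\label{lem:flat}
An irreducible density satisfies $\|Ua-1\|_2^2\lesssim\kappa$.
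\end{lemma}
\begin{proof}
\emph{First-order conditions.} Let $\phi>0$ satisfy $\E[a\phi]=1$, and write $\E_\phi$ for expectation under the density $a\phi$. Remove $t\,a\phi$ from $a$ for small $t>0$. On lines with $\sigma_i(a)<c_0$, the value of $\sigma_i$ increases by at most $t$ times the standard deviation of $\phi$, up to $O(t^2)$. On other lines it cannot increase. We also have $\psi'(x)y\le\psi(x)/4+16\psi(y)$, as one sees by comparing $y$ with $x/8$. Put
\[
\mathcal A_J=\sum_{i\in J}\E_\phi\psi(\sigma_i(a)),\qquad\mathcal W=\sum_i\E_\phi\psi(d_i(\phi)).
\]
Discarding the removed part gives \eqref{eq:D}. If $\phi$ depends only on $x_J$, then splitting the removed part by $x_J$ gives \eqref{eq:F}:
\begin{align}
\tfrac12\mathcal A_I+\nu\E_\phi\log a&\le\kappa+18\mathcal W,\label{eq:D}\\
\tfrac12\mathcal A_J+\nu\E_\phi\log a_J&\le\lambda|J|+18\mathcal W.\label{eq:F}
\end{align}

\emph{An extremal pair.} Let $q<2$ be the hypercontractive exponent of $U$, and fix $s$ with $\max(q,3/2)<s<2$. For $J\subseteq I$ let
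\[
N_J=\max\bigl\{\E[a_Jf\,Uh]:\ f,h\ge0,\ \E[a_Jf^s]=\E h^2=1\bigr\},
\]
where $f,h$ depend on the coordinates in $J$. Then $N_J\ge1$ and $N_I\ge\|Ua\|_2$. It suffices to prove $\log N_I\lesssim\kappa$.

We may choose maximizers with $h=U(a_Jf)/N_J$ and $f^{s-1}=Uh/N_J$. Let $x$ be uniform, let $\tilde x$ be a $U$-noisy copy of $x_J$, and let $\pi$ be their joint law reweighted by $a(x)f(x)h(\tilde x)/N_J$. The marginal densities of $\pi$ are $af^s$ and $h^2$. We use $\phi=f^s$.

Let $D$ be the relative entropy of $(x_J,\tilde x)$ under $\pi$ with respect to the unweighted law. Let $D_1,D_2$ be the relative entropies of its two marginals. The densities above give
\[
\log N_J=(1-1/s)\E_\pi\log a_J+D_1/s+D_2/2-D.
\]
Hypercontractivity, applied to the $q$-th roots of the marginal densities, and Jensen's inequality give $D_1+D_2\le qD$. Hence
\begin{equation}\label{eq:ent}
\log N_J+(1-q/s)D\le\E_\pi\log a_J .
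\end{equation}

\emph{The extremal pair is cheap.} Fix $i\in J$. Let $u$ be the bias of $af$ on a line in direction $i$, so that $\|u\|=d_i(af)$. The equation for $h$ says that its bias is $\rho\bar u$, where $\bar u$ is a weighted average of $u$ over lines. The conditional law of the line given $\tilde x$ has density $(1+\rho u(\tilde x_i))/(1+\rho\bar u(\tilde x_i))$ relative to these weights. Therefore
\begin{equation}\label{eq:loc}
d_i(h)\lesssim\E_\pi[\sigma_i(af)\mid\tilde x],\qquad\text{and}\qquad d_i(h)\le2\rho\,\E_\pi[d_i(af)\mid\tilde x]\ \text{ if }d_i(h)<c_0 .
\end{equation}

Given $\tilde x$, the law of $x_i$ is the noise law reweighted by $1+\bar u$. Pinsker's inequality and superadditivity of relative entropy against a product law give $\sum_i\E_\pi d_i(h)^2\lesssim D$. Exchanging the roles of $x$ and $\tilde x$ gives the same statements with $(Uh,h)$ in place of $(h,af)$.

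Suppose that $t=d_i(h)$ is at most a constant $c_1$ much smaller than $c_0$. By \eqref{eq:loc}, $t\le4\rho\E_\pi[\sigma_i(af)\mid\tilde x]+C\alpha$, where $\alpha=\pi(\sigma_i(af)=c_0\mid\tilde x)$. If the first summand is the larger one, we apply convexity of $\psi$. Otherwise $\psi(t)\le2C\Theta\sqrt{c_1}\,\alpha\le\rho\psi(c_0)\alpha$. For $t>c_1$ we have $\psi(t)\lesssim\Theta t^2$. So in all cases
\[
\psi(d_i(h))\le8\rho\,\E_\pi[\psi(\sigma_i(af))\mid\tilde x]+O(\Theta)d_i(h)^2,
\]
and likewise for $(Uh,h)$.

Let $\mathcal G=\sum_i\E_\pi\psi(d_i(h))$ and $\mathcal B=\sum_i\E_\pi\psi(d_i(Uh))$. Since $\sigma_i(f)\le4d_i(Uh)$, summing over $i$ gives
\[
\mathcal G\le16\rho(\mathcal A_J+16\mathcal B)+O(\Theta D),\qquad\mathcal B\le32\rho\,\mathcal G+O(\Theta D).
\]
Hence $\mathcal B\le10^{-5}\mathcal A_J+O(\Theta D)$. The function $\phi$ is proportional to a power of $Uh$ with exponent at most $3$, so $\mathcal W\le16\mathcal B+O(\Theta D)$. By \eqref{eq:ent}, it follows that $18\mathcal W\le\frac14\mathcal A_J+\frac\nu2\E_\pi\log a_J$.

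Substituting into \eqref{eq:F} and using \eqref{eq:ent}, we get
\begin{equation}\label{eq:junta}
\log N_J\le2\lambda|J|/\nu\qquad\text{for every }J .
\end{equation}
From now on, let $f,h,\pi$ be the objects for the full set $I$. Substituting into \eqref{eq:D} gives $\mathcal A_I+\nu D\lesssim\kappa$. So the variables $Z_i=\sigma_i(af)$ satisfy $\sum_i\E_\pi\psi(Z_i)\lesssim\kappa$.

\emph{Only few coordinates matter.} By maximality of $N_I$, the law $\pi$ is itself hypercontractive:
\[
\E_\pi[Z(x)Z'(\tilde x)]=\E[afZ\cdot U(hZ')]/N_I\le\|Z\|_{L^s(\pi)}\|Z'\|_{L^2(\pi)}\qquad(Z,Z'\ge0).
\]
Let $\alpha_i=\pi(Z_i>\Theta^2)$, so that $\sum_i\alpha_i\lesssim\kappa/\Theta^4$. By \eqref{eq:loc},
\[
\E_\pi d_i(h)^2\lesssim\|Z_i\|_{L^s(\pi)}^2\lesssim\E_\pi\psi(Z_i)+\alpha_i^{2/s}.
\]
Let $J=\{i:\alpha_i^{2/s-1}>\Theta^4\}$. Then $|J|\le\Theta^{-O(1)}$ and $\sum_{i\notin J}\E_\pi d_i(h)^2\lesssim\kappa$. By the log-Sobolev inequality, passing from $\tilde x$ to $\tilde x_J$ reduces $D_2$ by only $O(\kappa)$.

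For any law $\pi'$ of $(x_J,\tilde x_J)$, Jensen's inequality gives
\[
\log N_J\ge\tfrac12\KL(\pi'_{\tilde x}\,\|\,\text{uniform})-(1-\tfrac1s)\KL(\pi'_x\,\|\,a_J)-\E\KL\bigl(\pi'_{\tilde x\mid x}\,\|\,U(x,\cdot)\bigr).
\]
Equality holds for the full set $I$ and $\pi'=\pi$. The last two divergences do not increase when $\pi$ is replaced by its marginal on $J$. Therefore $\log N_I\le\log N_J+O(\kappa)$. For large $C_2$, \eqref{eq:junta} completes the proof.
\end{proof}

For a density $a$ of either player, write $\tilde a=\E[a\mid R]$ and $\tilde a_2=\E[a\mid R,R']$, where $R,R'$ are independent given that player's input. By Lemma \ref{lem:gadget}, $\tilde a_2-1$ is obtained from $Ua-1$ by an $L^2$ contraction followed by $U_{1/2}$. For irreducible $a$, hypercontractivity gives $\|\tilde a-1\|_p\le\|\tilde a_2-1\|_p\lesssim\sqrt\kappa$ for a constant $p>2$. Hence
\begin{equation}\label{eq:beta}
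\Pr[|\tilde a-1|>\varepsilon]+\E(\tilde a_2-1-\varepsilon)_+\le\beta,\qquad\text{where }\beta=O\bigl((\sqrt\kappa/\varepsilon)^p\bigr).
\end{equation}
Since $p>2$, we can choose $C_1$ so that $W\beta\le\varepsilon\kappa$.

\subsubsection{The Decision Tree}

The tree first samples the public coins. A \emph{piece} for a player is an assignment to some coordinates of her input, together with a density on the other coordinates.

A \emph{state} $s$ consists of a node $v$, a set $J$ of queried coordinates, values of $R_J$, and one piece for each player. We denote the two densities by $a$ and $b$. The last speaker's piece fixes exactly $J$, and the other piece fixes a subset of $J$. Let $\E_s$ and $\Pr_s$ refer to the input law of $(x,R,y)$ given $z$, conditioned on $R_J$ and on both assignments. Initially $J=\emptyset$ and $a=b=1$.

Suppose that Bob speaks next; the other case is symmetric. Let $f_o=B_{vo}/B_v$ be the probability that he sends the bit $o$. Consider finite families of pieces, where piece $l$ has a bit $o_l$, a mass $m_l\ge0$, an assignment $\alpha_l$ to a set $J_l\supseteq J$, and a density $b_l$. Put
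\[
\hat b_l=m_lb_l\,\frac{\1[y_{J_l}=\alpha_l]}{\Pr_s[y_{J_l}=\alpha_l]},\qquad X=\E_s\Bigl[\sum_l\hat b_l(y)\,\1[\tilde b(R)>1+\varepsilon]\Bigr].
\]
Subject to $\sum_{l:o_l=o}\hat b_l\le bf_o$ for both bits $o$, choose a family that minimizes
\begin{equation}\label{eq:obj}
\sum_lm_l\bigl(\cost(b_l)+\lambda|J_l\setminus J|\bigr)+\kappa\Bigl(1+2\varepsilon-\sum_lm_l\Bigr)+WX .
\end{equation}
The cost is continuous, so a minimizer exists by compactness and Carath\'eodory's theorem. The problem involves only Bob's sides of the rectangles, so it does not depend on the unqueried bits of $z$.

Every $b_l$ of positive mass is irreducible, because splitting leaves $X$ unchanged and discarding cannot increase it. We have $\sum_lm_l\le1+\varepsilon+X$, and comparison with the empty family gives $X\le\varepsilon$. So the tree can choose piece $l$ with probability $m_l/(1+2\varepsilon)$ and fail with the remaining probability. It then moves to the child $vo_l$ and queries $z_i$ for each $i\in J_l\setminus J$. For each such $i$, it draws $R_i$ from its law given $z_i$ and the fixed value of $y_i$.

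Let $\Pr(s)$ be the probability of reaching state $s$. Induction on the depth shows that, for every node $v$ and every $Z(x,R,y)\ge0$,
\begin{equation}\label{eq:dom}
\sum_{s\text{ at }v}\Pr(s)\,\E_s[abZ]\le\E[A_vB_vZ].
\end{equation}

\subsubsection{Analysis}

Fix $z$. Suppose that Alice has just moved from state $s^-$ to state $s$. Her density changed from $a^-$ to $a$, while Bob's density is $b$ in both states. Let $X^-$ be the value of $X$ for her family. Let $G_s$ be the set of values of $R$ outside $J$ for which
\[
\tilde a\ge1-\varepsilon,\qquad\tilde a^-\le1+\varepsilon,\qquad|\tilde b-1|\le\varepsilon .
\]
For the initial state, $G_s$ is everything. Define
\[
p_s(y)=\Pr\nolimits_s[G_s\mid y],\qquad\gamma_s=1-\Pr\nolimits_s[G_s],\qquad\Upsilon_s=\E_s[b\,p_s(1-p_s)].
\]

\begin{lemma}\label{lem:avg}
Let $\langle\cdot\rangle$ denote the sum over the successors $s$ of $s^-$, weighted by their transition probabilities. Then
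\[
\langle\gamma_s\rangle\le X^-/(1-\varepsilon)+3\beta,\qquad\langle\Upsilon_s\rangle\le(1+\varepsilon)\langle\gamma_s\rangle+2\beta .
\]
Moreover, $\langle\E_s[b\,p_sZ]\rangle\le(1+3\varepsilon)\E[bZ]$ for every function $Z\ge0$ on the domain of $b$.
\end{lemma}
\begin{proof}
Let $\omega_s(R)$ be the transition probability to $s$, multiplied by the indicator that $R$ agrees with the newly drawn rectangles, and divided by the prior probability of those rectangles. By Bayes' rule,
\[
\sum_s\omega_s\tilde a=\frac1{1+2\varepsilon}\,\E_{s^-}\Bigl[\sum_l\hat a_l\Bigm|R\Bigr]\le\tilde a^-.
\]
Hence $\sum_s\omega_s\1_{G_s}\le(1+\varepsilon)/(1-\varepsilon)\le1+3\varepsilon$ pointwise. This proves the last assertion.

For the first assertion, the event $\tilde a<1-\varepsilon$ contributes at most $\beta$ by \eqref{eq:beta}. Off this event, $\omega_s\le\omega_s\tilde a/(1-\varepsilon)$. By the displayed identity, the other two conditions contribute at most $(X^-+(1+\varepsilon)\beta)/(1-\varepsilon)$.

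For the second assertion, draw $R,R'$ independently given $y$. Then
\[
\langle\Upsilon_s\rangle=\E\Bigl[\tilde b_2(R,R')\sum_s\omega_s(R)\1[R\in G_s]\1[R'\notin G_s]\Bigr].
\]
Write $\tilde b_2\le(1+\varepsilon)+(\tilde b_2-1-\varepsilon)_+$. The functions $\omega_s(R)$ and $\1[R'\notin G_s]$ depend on disjoint coordinates, so the first part contributes at most $(1+\varepsilon)\langle\gamma_s\rangle$. The second contributes at most $(1+3\varepsilon)\beta$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{pro:tree}]
We bound \eqref{eq:obj} by exhibiting one feasible family. This family is used only in the analysis, so it may depend on $z$. Let $\zeta$ be $0$ on $[0,1-\varepsilon]$, be $1$ on $[1-\varepsilon/2,1]$, and be linear in between. Put $\phi=\zeta(p_s)^2$, so that $\phi\le p_s/(1-\varepsilon)$. Split the two functions $b\phi f_o$ according to $y_J$, and fix no further coordinates. This family satisfies
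\[
X\le\E_s[b\phi(1-p_s)]\le\frac{\Upsilon_s}{1-\varepsilon},\qquad
\sum_lm_l\ge\E_s[bp_s\phi]\ge(1-\varepsilon)(1-\gamma_s)-\frac{2\Upsilon_s}\varepsilon .
\]

To bound its cost, we use subadditivity of $\sigma_i$ and $\sqrt\psi$:
\[
\psi(\sigma_i(b\phi f_o))\le(1+\varepsilon)\psi(\sigma_i(b))+O(1/\varepsilon)\Bigl(\psi(\sigma_i(f_o))+\sigma_i(\phi)^2\1[\sigma_i(b)<c_0]\Bigr).
\]
We integrate against $b\phi f_o$, sum over $i\notin J$ and $o$, and average over states.
\begin{itemize}
\item The entropy of the family is at most $\E_s[b\phi\log^+b]+1$. By Lemma \ref{lem:avg}, the entropy and the first term together contribute at most $(1+O(\varepsilon))\cost(b)+O(\nu)$ on average.
\item We have $\sigma_i(f_o)\le2d_i(B_v)+2d_i(B_{vo})$ and $\phi\le2\E_s[a\mid y]$. By \eqref{eq:dom} and \eqref{eq:sparse}, the second term contributes $O(1/(\varepsilon N))=O(\varepsilon\kappa)$.
\item Let $\tau_i(y)^2$ be the variance of $\Pr_s[G_s\mid R_i,y]$ given $y$. The $R_i$ are independent given $y$, so $\sum_i\tau_i^2\le p_s(1-p_s)$. The function $\Pr_s[G_s\mid R_i,y]$ does not depend on $y_i$. By connectivity, the oscillation of $p_s$ on a line is at most a constant times the sum of $\tau_i$ over that line. Also, the average of $\phi\,\sigma_i(\phi)^2$ on a line is at most a constant times the squared oscillation of $\zeta(p_s)$. Since $b$ is nearly constant on the lines in question, the third term contributes $O(\Upsilon_s/\varepsilon^3)$.
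\end{itemize}

For round $t$, let $\mathcal C_t$, $\mathcal N_t$, $\mathcal L_t$ and $\mathcal X_t$ be the expectations of
\[
\sum_lm_l\cost(b_l),\qquad\sum_lm_l|J_l\setminus J|,\qquad1+2\varepsilon-\sum_lm_l,\qquad X
\]
for the chosen family. The expectations include the public coins, and failed runs contribute $0$. All four quantities are nonnegative, and we set them to $0$ for $t\le0$. Since $W=\varepsilon^{-4}$ and $W\beta\le\varepsilon\kappa$, the bounds above and Lemma \ref{lem:avg} give
\[
\mathcal C_t+\lambda\mathcal N_t+\kappa\mathcal L_t+W\mathcal X_t\le(1+O(\varepsilon))(\mathcal C_{t-2}+W\mathcal X_{t-1})+O(\varepsilon\kappa).
\]
With $\mathcal Z_t=\mathcal C_t+\mathcal C_{t-1}+W\mathcal X_t$, this becomes
\[
\mathcal Z_t+\lambda\mathcal N_t+\kappa\mathcal L_t\le(1+O(\varepsilon))\mathcal Z_{t-1}+O(\varepsilon\kappa).
\]
As $\varepsilon T\le1$, we obtain $\mathcal Z_t\lesssim T\varepsilon\kappa$ and $\sum_t(\lambda\mathcal N_t+\kappa\mathcal L_t)\lesssim T\varepsilon\kappa$. So the tree fails with probability $O(T\varepsilon)$ and makes $O(1/\lambda)$ queries in expectation. Stopping it after $1/(\lambda\varepsilon)=\Theta^{-O(1)}$ queries adds $O(\varepsilon)$ to the failure probability.

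Finally, $\E_s[ab]=\E_s[\tilde a\tilde b]\ge(1-\varepsilon)^2(1-\gamma_s)$. By \eqref{eq:dom}, the true probability of a leaf $v$ is at least $\sum_{s\text{ at }v}\Pr(s)(1-2\varepsilon-\gamma_s)$. Lemma \ref{lem:avg} bounds the mean of $\gamma_s$ over final states by $O(\mathcal X_T+\beta)=O(\varepsilon)$. The output of the tree is therefore within distance $O(T\varepsilon)\le\varepsilon_0$ of the transcript.
\end{proof}

To prove Theorem \ref{thm:sim}, apply Proposition \ref{pro:few} with error $\varepsilon_0/3$ and sample its public coins. The number $n$ of remaining coordinates satisfies $\log n=O(T+\log(1/\varepsilon_0))$. We may therefore apply Proposition \ref{pro:sparse} with $N=(T/\varepsilon_0)^{O(1)}$, and then Proposition \ref{pro:tree} with error $\varepsilon_0/3$. The resulting tree has depth $\Theta^{-O(1)}=2^{O(\log^3(T/\varepsilon_0))}$. \qed

\end{document}
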